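\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SP}{\mathrm{SP}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Isom}{Isom}
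\DeclareMathOperator{\Hom}{Hom}

\title{Birational moduli of non-uniruled varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct moduli spaces of birational classes of varieties in every positive Kodaira dimension. The objects are varieties of fixed dimension, Kodaira dimension and Iitaka volume, together with a polarised Calabi--Yau model of fixed degree for the generic fibre of the Iitaka fibration. Their birational classes have a quasi-projective coarse moduli space. It has a projective compactification which is finite over a moduli space of canonically polarised stable maps. This answers a question of Dervan and Ross.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Foreword}

Birational classes of varieties of general type have a moduli space, because each class contains exactly one canonical model. For other non-uniruled varieties the canonical model has smaller dimension and forgets most of the geometry, while minimal models are neither unique nor naturally polarised. Dervan and Ross observed that the base of an Iitaka fibration resembles a stable map to a moduli space of Calabi--Yau varieties. They asked whether K-stable maps can be used to form a birational moduli space of non-uniruled varieties \cite[Section 1.1]{DR}. The purpose of this paper is to construct such a space.

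There are three main points:
\begin{enumerate}[(i)]
\item No minimal model, polarisation or divisor has to be chosen on the variety. It is enough to polarise the generic fibre of its Iitaka fibration.
\item The only condition needed on a family is that the Iitaka volume be constant.
\item The resulting birational class is determined, up to finitely many choices, by a canonically polarised stable map.
\end{enumerate}

By a \emph{Calabi--Yau variety} we mean a normal projective variety $F$ with canonical singularities and $K_F\sim_\Q0$. Let $X$ be a smooth projective variety of dimension $n$ and Kodaira dimension $k\geq1$, and let $K\subset\C(X)$ be the function field of the base of its Iitaka fibration.

\begin{definition}[Marking]
A \emph{marking} of $X$ of degree $u$ consists of a Calabi--Yau model $F$ over $K$ of the generic fibre, and a Galois invariant isomorphism class of ample line bundles $A$ on $F_{\bar K}$ with $A^{n-k}=u$. Two marked varieties are \emph{birational} if some birational map $X\dashrightarrow X'$ induces an isomorphism $(F,A)\cong(F',A')$.
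\end{definition}

Every $X$ with a good minimal model admits a marking. That all non-uniruled varieties have such a model follows from the abundance and non-vanishing theorems announced in \cite{OAI}. Our proofs do not use that work.

Let $\Y$ be the moduli stack of polarised Calabi--Yau varieties of dimension $n-k$ and degree $u$. A marking is a point $\xi\in\Y(K)$. Conversely, let $K$ be any function field of transcendence degree $k$ and let $\xi\in\Y(K)$. Write $X(\xi)$ for a smooth projective model over $\C$ of the corresponding $K$-variety, and set
$$\vol(\xi)=\limsup_{\ell\to\infty}\frac{k!\,h^0(X(\xi),\ell K_{X(\xi)})}{\ell^k}.$$
This is positive exactly when $\xi$ is a marking of $X(\xi)$, and it is then the \emph{Iitaka volume}. Birational classes of marked varieties are therefore isomorphism classes of pairs $(K,\xi)$ of positive volume.

\begin{definition}[Family]\label{def:family}
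A \emph{family} over a variety $S$ is a smooth surjective morphism of varieties $U\to S$ with irreducible fibres of dimension $k$, together with a morphism $\xi:U\to\Y$. It has \emph{volume $v$} if $\vol(\xi_s)=v$ for all $s\in S$.
\end{definition}

We do not ask that $U\to S$ be proper, so this notion is purely birational. For example, a smooth polarised family of good minimal models gives a family of constant volume, by discarding the singular fibres of its relative Iitaka fibration.

\begin{theorem}[Birational Moduli Spaces]\label{thm:moduli}
Fix integers $1\leq k\leq n$ and $u\geq1$, and a rational number $v>0$. There is a seminormal quasi-projective variety $M=M(n,k,u,v)$ with the following properties.
\begin{enumerate}[(i)]
\item The points of $M$ are the birational classes of marked varieties of dimension $n$, Kodaira dimension $k$, degree $u$ and Iitaka volume $v$.
\item For every family of volume $v$ over a seminormal variety $S$, the induced map $S\to M$ is a morphism.
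\item There is such a family over a smooth variety $S$ for which $S\to M$ is proper and surjective.
\end{enumerate}
Moreover, any map from the set of these classes to a variety which satisfies (ii) is given by a unique morphism from $M$. Thus $M$ is a coarse moduli space.
\end{theorem}

For $k=n$ the marking is vacuous, and $M$ is the seminormalised moduli space of canonical models. The analogue for $k=0$ is Viehweg's moduli space \cite{Vie}.

\begin{remark}
The marking cannot be omitted. An abelian surface has finitely many principal polarisations up to automorphism \cite{NN}, but their number is unbounded \cite{Hay}. So no morphism from a finite cover of $\mathcal A_2$ to a variety has the birational classes as its fibres. Taking products with a fixed variety of general type gives the same obstruction for every $k$.
\end{remark}

\begin{center}*\end{center}

The construction goes through stable maps. We choose sections of a power of the Hodge bundle which embed the coarse space of $\Y$ in some $\pr^N$, and write $P$ for the dual projective space. Let $Z$ be the Proj of the canonical ring of a marked variety. Each point of $P$ gives a representative of the boundary in the canonical bundle formula, and these representatives sweep out a $\Q$-divisor $\Delta$ on $Z\times P$.

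\begin{theorem}[Compactification by Stable Maps]\label{thm:compact}
For a suitable choice of the sections, the projection
$$(Z\times P,\Delta)\to(P,\cO_P(N+2))$$
is a canonically polarised stable map for every point of $M$. The variety $M$ is a dense open subset of a projective variety $\overline M$, and this assignment extends to a finite morphism from $\overline M$ to a projective variety parametrising stable maps of the same form, with $Z$ possibly reducible.
\end{theorem}

Here \emph{stable} means that $(Z\times P,\Delta)$ is semi-log canonical and that $K_{Z\times P}+\Delta+\cO_P(N+2)$ is ample. Such maps are uniformly K-stable by a theorem of Dervan, recalled in \cite[Section 1.1]{DR}. The space $M$ is canonical, whereas $\overline M$ depends on choices. We make no claim about families over non-reduced bases.

Definition \ref{def:family} suffices because of the following result.

\begin{theorem}[Variation]\label{thm:variation}
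In any family the function $s\mapsto\vol(\xi_s)$ is constructible and lower semicontinuous. If it is a positive constant and the base is a smooth curve, then locally on the base the canonical models of the $X(\xi_s)$ form a flat projective family.
\end{theorem}

\subsection{Comparison with other work}

Birkar constructs projective moduli spaces of stable minimal models in all Kodaira dimensions \cite{Bir22}. His objects are minimal models with an effective polarising divisor, taken up to isomorphism, and one fixes all intersection numbers of this divisor with the canonical class. A single birational class then typically occurs in positive-dimensional families.

With the invariants of Theorem \ref{thm:moduli} fixed, boundedness of the canonical models is due to Birkar \cite{Bir21} and Jiao \cite{Jia21}, and birational boundedness of the varieties to Jiao \cite{Jia22}. We reprove a form of this which keeps track of markings. Birkar and Hacon show that generalised pairs, as they arise on the base, behave badly in families \cite{BH}. This is one reason to remember the map to $\Y$.

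The closest earlier work treats fibrations over curves. Hashizume and Hattori construct moduli spaces of these, with a polarisation on the total space \cite{HH23}. They prove quasi-projectivity in some cases by means of a quasi-finite morphism to a moduli space of quasimaps \cite{HH25}, and we borrow that idea. See also Hattori \cite{Hat} and Inchiostro--Zhao \cite{IZ}. Viewing a fibration as a map to a stack goes back to Abramovich--Vistoli \cite{AV}. To our knowledge, no moduli space of birational classes was previously known for general $0<k<n$.

Our main input is the Baily--Borel compactification of Bakker--Filipazzi--Mauri--Tsimerman \cite{BFMT}. For singular fibres it exists only after normalising $\Y$, and Section \ref{sec:cusp} provides a substitute on $\Y$ itself. Section \ref{sec:cbf} is a valuative form of the canonical bundle formula of Fujino--Mori \cite{FM}. For $k=n$, Theorem \ref{thm:variation} is a version of Koll\'ar's criterion for simultaneous canonical models \cite[Chapter 5]{Kol23}. The semicontinuity in general is a consequence of the work of Takayama \cite{Tak}.

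\subsection{Notation}

The ground field is $\C$. Varieties are reduced, separated and of finite type, and are assumed irreducible only when we speak of their function field. A \emph{divisor over} a function field is a prime divisor on some normal model, identified with its valuation. Pullbacks of line bundles are often omitted.

\section{Maps to the moduli stack of Calabi--Yau varieties}

\subsection{Preliminaries on the moduli stack}

We give $\Y$ its reduced structure and write $g:\F\to\Y$ for the universal family. The automorphisms of an object $(F,A)$ are the automorphisms of $F$ preserving the class of $A$. We use two standard facts; see \cite[Chapter 8]{Vie} and \cite[Chapter 8]{Kol23}, together with \cite{Bir23} for boundedness and \cite{Kaw} for openness of canonical singularities.
\begin{enumerate}[(i)]
\item $\Y$ is a separated Deligne--Mumford stack of finite type. There are an integer $r$ and a line bundle $\lambda^r$ on $\Y$ with $g^*\lambda^r=\omega^{[r]}_{\F/\Y}$, compatibly with base change.
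\item The coarse space $Y$ is quasi-projective, and $\lambda$ descends to an ample $\Q$-line bundle on $Y$.
\end{enumerate}
We enlarge $r$ so that $\lambda^r$ descends to a line bundle.

\'Etale locally on $Y$ we have $\Y=[V/G]$ and $Y=V/G$ with $G$ finite \cite[Lemma 2.2.3]{AV}. A point $\xi\in\Y(K)$ is then a $G$-torsor with an equivariant map to $V$. If a divisor $E$ over $K$ has a centre on $Y$, let $e(E)$ be the order of the inertia group of this torsor along $E$. It divides an integer $e_0$ depending only on $\Y$.

\begin{lemma}[Purity]\label{lem:purity}
Let $U$ be smooth, and let $\xi:U\dashrightarrow\Y$ be a rational map which induces a morphism $U\to Y$. Then $\xi$ extends to $U$ if and only if $e(E)=1$ for every prime divisor $E\subset U$. A finite extension whose ramification index along $E$ is divisible by $e(E)$ replaces $e(E)$ with $1$.
\end{lemma}

\begin{proof}
The diagonal of $\Y$ is finite, so extensions over normal varieties are unique and we may work \'etale locally. Let $\tilde U$ be the normalisation of $U$ in the torsor. It maps to $V$, since $V\to V/G$ is finite. So $\xi$ extends exactly when $\tilde U\to U$ is \'etale. The claims now follow from purity of the branch locus and Abhyankar's lemma.
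\end{proof}

\begin{lemma}[Lifts]\label{lem:lifts}
Let $U\to S$ be smooth with irreducible fibres of dimension $k$, and let $y:U\to Y$ be a morphism. Up to isomorphism at the generic point, each $y_s$ has finitely many lifts $U_s\to\Y$, and all of these occur among the fibres of a single family.
\end{lemma}

\begin{proof}
By Noetherian induction we may assume that $S$ is smooth and irreducible, and we may shrink $U$ and $S$ and pass to \'etale covers of $S$. The reduced substack of $\Y$ over $\overline{y(U)}$ has a dense open substack $[V/G]$, with $V$ irreducible and $G$ finite \cite[Section 6]{LMB}. Let $G_0$ be the kernel of the action. After shrinking, $G/G_0$ acts freely and $y$ maps $U$ into $V/G$. Then $y$ defines a homomorphism $\pi_1(U)\to G/G_0$, and a lift of $y_s$ is given by a lift to $G$ of its restriction to $\pi_1(U_s)$. There are finitely many of these, as $\pi_1(U_s)$ is finitely generated.

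We may assume that $U\to S$ is a topological fibre bundle with a section, so that $\pi_1(U)=\pi_1(U_s)\rtimes\pi_1(S)$. After a finite \'etale cover, $\pi_1(S)$ acts trivially on the finite set $\Hom(\pi_1(U_s),G)$ and maps trivially to $G/G_0$. Each lift then extends to $\pi_1(U)$ by sending $\pi_1(S)$ to the identity. The Riemann existence theorem gives finitely many morphisms $U\to\Y$ which restrict to all lifts on one fibre, and hence by local triviality on every fibre.
\end{proof}

\subsection{The Hodge bundle at infinity}

Let $K$ be a function field and $\xi\in\Y(K)$. For $\ell$ divisible by $r$, consider the one-dimensional $K$-vector space
$$\Omega_\ell=(\omega_K\otimes\xi^*\lambda)^{\otimes\ell}.$$
Its elements are rational $\ell$-canonical forms on $X=X(\xi)$. As the generic fibre is canonical, they are exactly the forms which are regular along every divisor over $\C(X)$ that is trivial on $K$. Any other divisor $\Gamma$ over $\C(X)$ satisfies $\ord_\Gamma|_K=c_\Gamma\ord_E$, for a divisor $E$ over $K$ and an integer $c_\Gamma\geq1$. We then say that $\Gamma$ lies over $E$.

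For $\alpha=\eta\otimes\sigma\in\Omega_\ell$ with $\eta\in\omega_K^\ell$, set
$$\rho_E(\alpha)=\min_{\Gamma\text{ over }E}\frac{\ord_\Gamma(\alpha)+\ell}{c_\Gamma},\qquad \ord_E(\sigma)=\rho_E(\alpha)-\ord_E(\eta)-\ell.$$
Here $\rho_E(\alpha)/\ell$ is a log canonical threshold over the generic point of $E$, so the minimum is attained on a log resolution. The number $\ord_E(\sigma)$ is independent of $\eta$. By definition, $\ord_E(\sigma)/\ell$ is the coefficient of $E$ in the moduli part of the canonical bundle formula. By the ramification formula, both $\rho_E$ and $\ord_E$ are multiplied by the ramification index under a finite extension of $K$.

The moduli part agrees with the Schmid extension of the Hodge bundle, so the result we need from \cite{BFMT} reads as follows.

\begin{theorem}[{\cite[Theorem 1.7, Corollary 1.8 and the discussion after it]{BFMT}}]\label{thm:BB}
The normalisation $Y^\nu$ of $Y$ has a normal projective compactification $\overline Y$ on which $\lambda$ extends to an ample $\Q$-line bundle with the following property. If $\xi$ lifts to the normalisation of $\Y$, then $\ord_E(\sigma)$ is the order of $\sigma$ as a rational section of the pullback of $\lambda^\ell$ under $\Spec\cO_E\to\overline Y$.
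\end{theorem}

Let $D$ be a scheme finite over $Y$. A \emph{test point} of $D$ consists of a point of $D$ with values in a function field $K$, a lift $\xi\in\Y(K)$ of its image in $Y$, and a divisor $E$ over $K$. Lifts always exist after a finite extension of $K$, and we make such extensions without comment. For a finite set $W$ of sections, $\ord_E(W)$ denotes the minimum of their orders.

\begin{lemma}\label{lem:norms}
There is a multiple $m_0\geq2$ of $r$ with the following property. Let $D^\nu$ be the normalisation of an irreducible closed subvariety $D\subset Y$. Then:
\begin{enumerate}[(i)]
\item There is a finite set $\Psi\subset H^0(D^\nu,\lambda^{m_0})$ without common zeros such that $\ord_E(\Psi)=0$ at every test point.
\item $D^\nu$ has a normal projective compactification $\overline D$ with an ample extension of $\lambda^{m_0}$ which computes $\ord_E$ at every test point.
\end{enumerate}
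\end{lemma}

\begin{proof}
Let $\delta$ bound the cardinality of the fibres of $Y^\nu\to Y$. Choose finitely many sections $g_j$ of a very ample power $\lambda^a$ on $\overline Y$ such that, given any $\delta$ points, some $g_j$ vanishes at none of them. Sufficiently many sections in general linear position will do. Set $m_0=a\,\delta!$.

Let $D'$ be the normalisation of a component of the preimage of $D$ in $Y^\nu$ which dominates $D$. Then $D'\to D^\nu$ is finite of degree $\delta'\leq\delta$. Let $\Psi$ consist of the norms of the $g_j$, raised to the power $\delta!/\delta'$. At any point the norm of $g_j$ is the product of its values at the preimages, counted with multiplicity. At a test point each factor has non-negative order by Theorem \ref{thm:BB}, and for some $j$ all factors have order zero. This proves (i).

The morphism defined by $\Psi$ is quasi-finite. Indeed, on a contracted curve some element of $\Psi$ would have order zero at every place, so $\lambda$ would have degree zero on a curve in $\overline Y$. Let $\overline D$ be the normalisation in $\C(D)$ of the closure of the image. It contains $D^\nu$ as an open subset by Zariski's main theorem, and the pullback of $\cO(1)$ is the extension required in (ii).
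\end{proof}

From now on all exponents of $\lambda$ are multiples of $m_0$.

\subsection{Cusp forms}\label{sec:cusp}

The sections in Lemma \ref{lem:norms} need not descend to $Y$. We show that sections on $Y$ can do almost as well.

Fix a projective compactification of $Y$. At a test point, let $\partial_E\geq0$ be the order along $E$ of the ideal of its boundary. For a closed subscheme $D\subset Y$, call a section $s\in H^0(D,\lambda^m)$ \emph{cuspidal} if $\ord_E(s)>0$ at all test points of $D$ with $\partial_E>0$.

Apply Lemma \ref{lem:norms} to the components of $D_{\mathrm{red}}$ to obtain $D^\nu\subset\overline D$, and let $\cI$ be the ideal of $\overline D\setminus D^\nu$. A section is cuspidal exactly when its pullback extends to $\overline D$ and lies in $\cI\lambda^m$. Since $D^\nu\to Y$ is finite, the Nullstellensatz gives a constant $C$, depending only on $D$, with
\begin{equation}\label{eq:compare}
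C^{-1}\partial_E\leq\ord_E(\cI)\leq C\partial_E.
\end{equation}
It follows that any section has order at least $-C'\partial_E$, a cuspidal section has order at least $\partial_E/C'$, and a finite set without common zeros has order at most $C'\partial_E$. Here $C'>0$ depends on the sections but not on the test point.

\begin{proposition}\label{prop:cusp}
For every closed subscheme $D\subset Y$ and every $\epsilon>0$, there are an integer $m>0$ and a finite set $W\subset H^0(D,\lambda^m)$ of cuspidal sections without common zeros such that $\ord_E(W)\leq\epsilon m\partial_E$ at every test point of $D$.
\end{proposition}

\begin{proof}
We use induction on $\dim D$, starting from the empty scheme.

$(i)$ ($D$ is reduced)

Let $D_1\subset D$ be the conductor subscheme of $D^\nu\to D$, and let $G\subset\overline D$ be the schematic closure of its preimage. A section on $D^\nu$ descends to $D$ if its restriction to $G\cap D^\nu$ comes from $D_1$. By induction there is a set $W_1\subset H^0(D_1,\lambda^{m_1})$ as in the statement.

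We claim that for $s\in W_1$ and $j\gg0$, the pullback of $s^j$ extends to a section of $\cI\cO_G\otimes\lambda^{jm_1}$. Work on an affine open subset $\Spec R\subset G$ where $\lambda^{m_1}$ is trivial, and put $I=\cI R$. Then $s$ is a function on the complement of $V(I)$. Being cuspidal, it extends to the normalisation of $G_{\mathrm{red}}$ and vanishes over $V(I)$. Hence $R[s]$ is finite over $R$, and $s$ lies in the radical of $IR[s]$. The finite $R$-module $R[s]/I$ is supported on $V(I)$, so it is killed by a power of $I$. Therefore $s^j\in I$ for $j\gg0$, as claimed.

By Serre vanishing, for $j\gg0$ each $s^j$ lifts to a section $\tilde s$ of $\cI\lambda^{jm_1}$ on $\overline D$. Let $\mathfrak a$ be the ideal generated by the $\tilde s$. For $i\gg0$ put $m=ijm_1$. Let $W$ consist of the monomials of degree $i$ in the $\tilde s$, together with sections generating $\cI\cI_G\lambda^m$. All of these descend to cuspidal sections on $D$. Their base ideal on $\overline D$ is $\mathfrak a^i+\cI\cI_G$.

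Put $b=\lceil\epsilon Cjm_1\rceil$. By \eqref{eq:compare} we have $\ord_E(\mathfrak a)\leq b\ord_E(\cI)$ at the test points of $G$. Thus $\cI^b\cO_G$ is integral over $\mathfrak a\cO_G$, and so $\cI^{b(i+c)}\subset\mathfrak a^i+\cI_G$ for some $c$ independent of $i$. The base ideal of $W$ therefore contains $\cI^{b(i+c)+1}$. So $W$ has no common zeros on $D$, and taking first $j$ and then $i$ large gives $\ord_E(W)\leq2C^2\epsilon m\partial_E$. This suffices, as $C$ is independent of $\epsilon$.

$(ii)$ (the general case)

Take a set $W_1\subset H^0(D_{\mathrm{red}},\lambda^{m_1})$ as in the statement. As $\lambda$ is ample, there are finitely many sections $t\in H^0(D,\lambda^a)$ whose non-vanishing loci $D_t$ are affine and cover $D$. Lift $s\in W_1$ to a section $\tilde s$ on $D_t$. On each member of a finite affine cover of $D$, the section $\tilde s$ is the sum of a regular section and a nilpotent section defined where $t\neq0$. By the binomial theorem there is a $j$, independent of $i$, such that $t^j\tilde s^{\,i}$ extends to each member of the cover. Enlarging $j$ by a fixed amount makes the extensions glue.

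Let $W$ be the set of these extensions as $s$ and $t$ vary. It has no common zeros. By the estimates following \eqref{eq:compare}, for $i\gg0$ its elements are cuspidal and $\ord_E(W)\leq2\epsilon(im_1+ja)\partial_E$.
\end{proof}

For a finite set $W$ of sections of $\lambda^m$, write $o_E(W)=\ord_E(W)/m$.

\begin{corollary}\label{cor:systems}
There are finite sets $W_1,W_2,\dots$ of sections of powers of $\lambda$ on $Y$, each defining an immersion of $Y$ in a projective space, such that at all test points
$$0\leq o_E(W_{i+1})\leq\min\{o_E(W_i),\partial_E/i\}.$$
\end{corollary}

\begin{proof}
For $W_1$, multiply sections defining an immersion by high powers of cuspidal sections without common zeros. Given $W_i$, take $W$ from Proposition \ref{prop:cusp} with $D=Y$ and $\epsilon=1/i$. Let $W_{i+1}$ consist of all monomials in $W_i$ and all monomials in $W$ of some common weight.
\end{proof}

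\section{Iitaka fibrations and stable maps}

\subsection{The canonical bundle formula}\label{sec:cbf}

Let $\xi\in\Y(K)$ have volume $v>0$, and put $R_\ell=H^0(X(\xi),\ell K_{X(\xi)})\subset\Omega_\ell$. The ring $\bigoplus R_\ell$ is finitely generated \cite{BCHM}. Its Proj is a normal projective model $Z=Z(\xi)$ of $K$. It carries an ample $\Q$-line bundle $L$ with $L^k=v$, and for divisible $\ell$ the space of rational sections of $\ell L$ is $\Omega_\ell$. For such $\ell$ and a divisor $E$ over $K$, put
$$a_E=\min_{\alpha\in R_\ell}\rho_E(\alpha)/\ell.$$
The order along $E$ of $\alpha\in\Omega_\ell$, viewed as a section of $\ell L$, is then $\rho_E(\alpha)-\ell a_E$.

\begin{proposition}\label{prop:cbf}
We have $a_E>0$ for all $E$. If $E$ is a prime divisor on $Z$, then
$$a_E\in\Big\{\frac{j}{m_0c}\ :\ j,c\in\mathbb Z,\ 1\leq j\leq m_0,\ c\geq1\Big\}.$$
If in addition $a_E=1$ and $E$ has a centre on $Y$, then $e(E)=1$.
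\end{proposition}

\begin{proof}
For $\Gamma$ over $E$, the number
$$\beta_\Gamma=\frac{\ord_\Gamma(\alpha)+\ell-c_\Gamma\rho_E(\alpha)}{\ell}\geq0$$
is independent of $\ell$ and of $0\neq\alpha\in\Omega_\ell$, and it vanishes for some $\Gamma$. Apply Lemma \ref{lem:norms} to the closure of the image of $\xi$ in $Y$. This gives $\alpha\in\Omega_{m_0}$ with $\rho_E(\alpha)\in\mathbb Z$, so $m_0\beta_\Gamma\in\mathbb Z$. Hence
$$t_E=\sup_{\Gamma\text{ over }E}\frac{1-\beta_\Gamma}{c_\Gamma}$$
is attained and lies in the set displayed in the statement. A form $\alpha\in\Omega_\ell$ is regular along all $\Gamma$ over $E$ exactly when $\rho_E(\alpha)\geq\ell t_E$. In particular $a_E\geq t_E>0$.

Suppose that $\xi$ extends over $\cO_E$, giving a family $\F'$ with special fibre $F_0$. Then $\ord_E(\sigma)$ is the usual order of $\sigma$, and $\beta_\Gamma$ is the log discrepancy of $\Gamma$ for $(\F',F_0)$. This pair is plt by inversion of adjunction. So $F_0$ is the only divisor over $E$ with $\beta=0$, and $t_E=1$. It follows that on any model of $K$ we have $a_E=t_E=1$ for all but finitely many $E$.

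Choose a resolution $\pi:Z'\to Z$ such that every prime divisor of $X(\xi)$ is trivial on $K$ or lies over a prime divisor of $Z'$. This requires extracting only finitely many divisors. Membership of $R_\ell$ can then be tested on the prime divisors of $Z'$, so for divisible $\ell$
$$R_\ell=H^0\Big(Z',\ell\Big(\pi^*L+\sum_{E\subset Z'}(a_E-t_E)E\Big)\Big).$$
Thus adding the effective divisor $\sum(a_E-t_E)E$ to $\pi^*L$ does not increase its volume. The derivative of the volume at $\pi^*L$ in the direction $E$ is $k\,\pi^*L^{k-1}\cdot E$ \cite[Theorem A]{BFJ}, which is positive unless $E$ is exceptional. Therefore $a_E=t_E$ for all $E\subset Z$.

Finally, suppose that $t_E=1$ and that $E$ has a centre on $Y$. Then some $\Gamma$ over $E$ has $c_\Gamma=1$ and $\beta_\Gamma=0$, and this persists under extensions of $K$ unramified at $E$. Put $e=e(E)$ and let $x$ be a uniformiser of $E$. After such an extension, $\xi$ extends over $\cO_E[x^{1/e}]$. The inertia group $\mu_e\subset G$ fixes the image in $V$ of the closed point, so it acts faithfully on the special fibre $F_0$. A divisor above $\Gamma$ again has $\beta=0$, so it is $F_0$. By faithfulness $F_0$ is unramified over $\Gamma$. Hence $1=c_\Gamma=\ord_{F_0}(x)=e$.
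\end{proof}

\subsection{Quasimaps and stable maps}\label{sec:quasimaps}

Fix integers $m\geq2$ and $N\geq1$, and let $H$ denote a general hyperplane in $\pr^N$.

\begin{definition}
A \emph{quasimap} $(Z,B,p)$ consists of a normal variety $Z$, an effective $\Q$-divisor $B$ and a rational map $p:Z\dashrightarrow\pr^N$, such that $K_Z+B+\frac1mp^*H$ is $\Q$-Cartier. On a resolution $\pi:Z'\to Z$ on which $p$ becomes a morphism $p'$, write
$$K_{Z'}+B'+\tfrac1mp'^*H=\pi^*\big(K_Z+B+\tfrac1mp^*H\big).$$
The \emph{log discrepancy} of $E\subset Z'$ is one minus its coefficient in $B'$. The quasimap is \emph{klt} (resp.\ \emph{lc}) if all log discrepancies are positive (resp.\ non-negative).
\end{definition}

Let $P$ be the dual of $\pr^N$. Fix $3N(N+2)$ hyperplanes $\Theta_j\subset P$ in general position, and put $\Theta=\frac1{3N}\sum\Theta_j$, which has degree $N+2$. We use the same letters for their pullbacks. Given a quasimap, let $I\subset Z\times P$ be the closure of $\{(z,h):p(z)\in h\}$, and put
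$$\Delta=B\times P+\tfrac1mI.$$
Then $K_{Z\times P}+\Delta+\Theta$ is $\Q$-linearly equivalent to the exterior sum of $K_Z+B+\frac1mp^*H$ and $\cO_P(1+\frac1m)$.

\begin{lemma}\label{lem:product}
A quasimap is klt (resp.\ lc) if and only if $(Z\times P,\Delta+\Theta)$ is.
\end{lemma}

\begin{proof}
Choose $Z'$ so that $\Sigma=\Supp B'$ has simple normal crossings. The crepant pullback of the pair is $(Z'\times P,B'\times P+\frac1mI'+\Theta)$, where $I'$ is the incidence divisor of $p'$. So $E\times P$ has the same log discrepancy as $E$, which gives one direction.

On each $\{z\}\times P$, the divisor $\frac1mI'+\Theta$ has multiplicity at most $\frac12+\frac13$ everywhere. Complete $\Sigma$ to a full set of coordinate hyperplanes at $z$ and apply inversion of adjunction repeatedly. This shows that $\big(Z'\times P,\Sigma\times P+\frac65(\frac1mI'+\Theta)\big)$ is lc. The other direction follows, since lowering all coefficients of an lc boundary on a smooth variety makes it klt.
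\end{proof}

\begin{lemma}\label{lem:rigid}
Let $Z$ and $Z'$ be irreducible projective varieties, and suppose that the pairs $(Z\times P,\Delta+\Theta)$ and $(Z'\times P,\Delta'+\Theta)$ have ample log canonical classes. An isomorphism between them which preserves each $\Theta_j$ has the form $\tau\times\mathrm{id}_P$.
\end{lemma}

\begin{proof}
The isomorphism preserves $\cO_P(1)$ and rescales the equation of each $\Theta_j$. By general position the scalars agree, so it commutes with the projections to $P$. It is thus given by a morphism from $P$ to the scheme of isomorphisms $Z\to Z'$ which respect the restricted log canonical classes. That scheme is affine, so the morphism is constant.
\end{proof}

We return to $\xi$ and $(Z,L)$ as in Section \ref{sec:cbf}. Let $W=\{\varphi_0,\dots,\varphi_N\}\subset\xi^*\lambda^m$ be elements, not all zero, with $o_E(W)\geq0$ for all $E$. Repetitions are allowed, so we may assume $N\geq1$. They define a rational map $p:Z\dashrightarrow\pr^N$, and we set
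\begin{equation}\label{eq:B}
B=\sum_{E\subset Z}\big(1-a_E+o_E(W)\big)E.
\end{equation}
This is effective by Proposition \ref{prop:cbf}.

A non-zero linear combination $\varphi$ of the $\varphi_i$ is a rational section of $m(L-K_{Z'})$ on any resolution $Z'$. As such, its order along $E$ is $m(1-a_E)+\ord_E(\varphi)$. Hence $(Z,B,p)$ is a quasimap with
$$K_Z+B+\tfrac1mp^*H\sim_\Q L,$$
and the log discrepancy of $E$ is $a_E-o_E(W)$. Moreover, if $h_i$ are the coordinates on $P$, then $m\Delta$ is the divisor of the rational section $\sum h_i\varphi_i$ of $m(L-K_Z)\boxtimes\cO_P(1)$.

Now let $W$ be one of the sets in Corollary \ref{cor:systems}, so that $Y\subset\pr^N$. Let $U(Z,\Delta)$ be the set of smooth points $z\in Z$ such that $\{z\}\times P\not\subset\Supp\Delta$, and such that the hyperplane cut out by $m\Delta$ on $\{z\}\times P$ is a point of $Y$. Equivalently, $z$ is a smooth point outside $\Supp B$ at which $p$ is defined, and $p(z)\in Y$. This set is open and dense.

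\begin{lemma}\label{lem:regular}
The point $\xi$ extends to a morphism $U(Z,\Delta)\to\Y$.
\end{lemma}

\begin{proof}
A prime divisor of $U(Z,\Delta)$ has a centre on $Y$, and it has $a_E=1$ by \eqref{eq:B}. Apply Proposition \ref{prop:cbf} and Lemma \ref{lem:purity}.
\end{proof}

\subsection{Variation in families}

Here we prove Theorem \ref{thm:variation}, in a more precise form.

\begin{definition}
A \emph{simultaneous canonical model} of a family $(U\to S,\xi)$ of positive volume consists of
\begin{enumerate}[(i)]
\item a flat projective morphism $\cZ\to S$ with a relatively ample line bundle $\cL$,
\item an open immersion $U'\subset\cZ$ over $S$, where $U'\subset U$ is open and meets every fibre,
\item an isomorphism $\cL|_{U'}\cong(\omega_{U'/S}\otimes\xi^*\lambda)^\ell$ for some $\ell$.
\end{enumerate}
Over each $s\in S$, these are required to restrict to $(Z(\xi_s),\ell L)$ with its tautological identifications.
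\end{definition}

\begin{proposition}\label{prop:generic}
Consider a family over an irreducible variety $S$. Over some smooth dense open subset of $S$ the volume is constant, and if it is positive there is a simultaneous canonical model.
\end{proposition}

\begin{proof}
After shrinking $S$, there is a smooth projective morphism $f:\X\to S$ which is fibrewise birational to $U\times_\Y\F$. By invariance of plurigenera \cite{Siu}, each $f_*\omega_{\X/S}^\ell$ is locally free with fibres $R_\ell(\xi_s)$. So the volume is constant.

Suppose it is positive. Choose $\ell$ such that the $\ell$-th Veronese subring of the canonical ring of the generic fibre is generated in degree one. Let $\cZ$ be the closure of the image of $U$ in $\pr(f_*\omega_{\X/S}^\ell)$. After shrinking again, $\cZ$ is flat over $S$ with normal fibres, and it is fibrewise birational to $U$. The homogeneous coordinate ring of $\cZ_s$ is a subring of $\bigoplus_jR_{j\ell}(\xi_s)$ with the same Hilbert polynomial. The two rings therefore agree in large degrees, and $\cZ_s=Z(\xi_s)$.
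\end{proof}

\begin{proposition}\label{prop:special}
Consider a family over a smooth curve $S$ whose general fibre has volume $v$, and let $0\in S$. Then $\vol(\xi_0)\leq v$. If $\vol(\xi_0)=v>0$, there is a simultaneous canonical model over a neighbourhood of $0$.
\end{proposition}

\begin{proof}
Choose a smooth model $\X$ of $U\times_\Y\F$, projective over $S$, on which the fibre $U_0\times_\Y\F$ appears as a smooth component $\Gamma$ of $\X_0$. It has multiplicity one. Let $\cO=\cO_{S,0}$. Let $\Lambda_\ell$ be the $\cO$-module of rational sections of $\omega_{\X/S}^\ell$ which are regular on the generic fibre and along $\Gamma$. The generic fibre is geometrically integral, so $\ord_\Gamma$ remains a valuation after completing $\cO$. Hence $\Lambda_\ell$ is a lattice in the space of $\ell$-canonical forms on the generic fibre.

Restriction to $\Gamma$ embeds $\bar\Lambda_\ell=\Lambda_\ell\otimes_\cO\C$ in the space $\Omega_\ell$ attached to $\xi_0$. Takayama's extension theorem \cite[Theorem 3.1]{Tak} states that every section of $\ell K_\Gamma$ extends to a section of $\ell(K_\X+\Gamma)$ near $\X_0$. Since $\Gamma\leq\X_0$, and $\X_0$ is principal near the fibre, this gives
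$$R_\ell(\xi_0)\subset\bar\Lambda_\ell.$$
The dimension of $\bar\Lambda_\ell$ is the plurigenus of the general fibre, so $\vol(\xi_0)\leq v$.

Suppose that $\vol(\xi_0)=v>0$, and write $(Z,L)$ for the canonical model of $\xi_0$. We claim that $\bar\Lambda_\ell=R_\ell(\xi_0)$ for all sufficiently divisible $\ell$. Otherwise some $\alpha\in\bar\Lambda_\ell$, viewed as a section of $\ell L$, has a pole along a prime divisor of $Z$. On a resolution $\pi:Z'\to Z$, the space $R_\ell(\xi_0)+\C\alpha$ defines a birational free linear system of class $D=\ell\pi^*L+D'$, where $D'$ is effective and not exceptional. Since $D$ and $\pi^*L$ are nef,
$$D^k\geq D\cdot(\ell\pi^*L)^{k-1}>\ell^kv.$$
The algebra generated by this space then grows faster than $\bigoplus_j\bar\Lambda_{j\ell}$, which contains it. This contradiction proves the claim.

By Nakayama's lemma, $\bigoplus_j\Lambda_{j\ell}$ is generated in degree one for divisible $\ell$. Its Proj is flat over $\cO$, has special fibre $Z$, and agrees generically with the model of Proposition \ref{prop:generic}. The birational map from $U$ to it is defined at the generic point of $U_0$, and sends that point to the generic point of $Z$. It is therefore an isomorphism there. Spreading out gives the required model.
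\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:variation}]
Constructibility follows from Proposition \ref{prop:generic} by Noetherian induction. Semicontinuity of a constructible function can be tested on curves, so the rest is Proposition \ref{prop:special}.
\end{proof}

\begin{lemma}\label{lem:family}
Let $\cZ\to S$ be a simultaneous canonical model over a smooth variety, and let $W$ be one of the sets in Corollary \ref{cor:systems}. There is a quasimap on $\cZ$ whose divisor $\Delta$ contains no fibre of $\cZ\times P\to S$ and restricts on each fibre to the divisor attached to $\xi_s$. The class $K_{\cZ\times P/S}+\Delta+\Theta$ is $\Q$-Cartier and relatively ample. The set of $s$ for which the quasimap of $\xi_s$ is klt is open.
\end{lemma}

\begin{proof}
We may assume that $m$ divides $\ell$. Let $\ell\Delta$ be the divisor of the rational section $(\sum h_i\varphi_i)^{\ell/m}$ of $(\cL\otimes\omega_{\cZ/S}^{[-\ell]})\boxtimes\cO_P(\ell/m)$. It contains no fibre, because $W$ has no common zeros on $Y$. Its restrictions can be computed on the smooth locus of $\cZ\to S$, whose complement has codimension at least two in each fibre. So they are as claimed, and in particular $\Delta$ is effective. The log canonical class is $\frac1\ell\cL\boxtimes\cO_P(1+\frac1m)$. The last statement follows from Lemma \ref{lem:product} and the openness of the klt condition in such a family.
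\end{proof}

\section{Moduli spaces of birational classes}

We now fix $n,k,u,v$, and call a pair $(K,\xi)$ with these invariants an \emph{object}. We prove in turn boundedness, separatedness and the existence of limits, and then form a quotient.

\subsection{Boundedness}

\begin{proposition}\label{prop:bounded}
There is a family of volume $v$ in which every object occurs. The numbers $a_E$, for $E$ a prime divisor on the canonical model of an object, have a common denominator.
\end{proposition}

\begin{proof}
Given an object, apply Section \ref{sec:quasimaps} to the set $\Psi$ which Lemma \ref{lem:norms} attaches to the closure of the image of $\xi$. The resulting quasimap has log discrepancies $a_E>0$. So $(Z,B+\frac1{m_0}p^*H)$ is a klt pair with ample log canonical class of volume $v$. By Proposition \ref{prop:cbf}, its coefficients lie in a fixed set satisfying the descending chain condition. Hacon--McKernan--Xu prove that such pairs are bounded and that only finitely many coefficients occur \cite[Theorem 1.1]{HMX}. This gives the common denominator. It also shows that $Z$ has a very ample divisor in a fixed multiple of $L$.

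Now let $(Z,B,p)$ be the quasimap defined by $W_1$ instead. We have
$$\big(B+\tfrac1mp^*H\big)\cdot L^{k-1}=(L-K_Z)\cdot L^{k-1},$$
which is bounded above, and $B$ has bounded denominators. So $\Supp B$ and $p$ have bounded degree. The morphisms $U(Z,\Delta)\to Y$ therefore all occur among the fibres of a single $U\to S$ with a morphism $U\to Y$. By Lemmas \ref{lem:regular} and \ref{lem:lifts}, all objects occur in one family. The locus where its volume is $v$ is constructible by Theorem \ref{thm:variation}, and we restrict to a stratification of this locus.
\end{proof}

\begin{proposition}\label{prop:klt}
For $i\gg0$, the quasimap defined by $W_i$ is klt for every object.
\end{proposition}

\begin{proof}
First fix an object. The $a_E$ are the log discrepancies of the klt quasimap defined by $\Psi$. Take a log resolution of it on which the ideal of the boundary of $Y$ also becomes a divisor, having simple normal crossings with $B'$. This shows that there is a $c>0$ with $a_E>c\,\partial_E$ for all $E$. By Corollary \ref{cor:systems}, for $i\gg0$ we have $a_E>o_E(W_i)$ for all $E$, so the quasimap defined by $W_i$ is klt.

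By Propositions \ref{prop:bounded} and \ref{prop:generic}, all objects occur in a family over a smooth variety $S$ with a simultaneous canonical model. The locus in $S$ where $W_i$ gives a klt quasimap is open by Lemma \ref{lem:family}. These loci increase with $i$ and cover $S$, so one of them is all of $S$.
\end{proof}

From now on we fix such a set $W=W_i$. We also fix an integer $q$ such that $q\Delta$ is integral for every object.

\subsection{Separatedness and limits}

We use the following results on stable pairs.
\begin{enumerate}[(i)]
\item Stable pairs of fixed dimension and volume, with a boundary written as a combination of labelled integral divisors with fixed rational coefficients, have a projective coarse moduli space. The scheme of isomorphisms between two stable families is finite over the base \cite[Chapter 8]{Kol23}.
\item Over a smooth base $S$, a flat family of semi-log canonical pairs with $\Q$-Cartier, relatively ample log canonical class is stable. A projective morphism $f:(\mathcal V,\mathcal D)\to S$ with such a log canonical class is stable if and only if $(\mathcal V,\mathcal D+f^*G)$ is semi-log canonical for every simple normal crossing divisor $G$ on an open subset of $S$ \cite[Chapter 4, especially Corollary 4.55]{Kol23}.
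\end{enumerate}

Let $\SP$ be the moduli space containing the pairs $(Z\times P,\Delta+\Theta)$, with labelled divisors $q\Delta$ and $\Theta_j$. Their volume depends only on $k,v,m,N$. By Lemma \ref{lem:product} and Proposition \ref{prop:klt}, every object defines a point of $\SP$.

\begin{definition}
A \emph{model} over a smooth variety $S$ consists of a stable family $(\cZ\times P,\Delta+\Theta)\to S$ with irreducible fibres, an open subset $U\subset\cZ$ which is smooth and surjective over $S$, and a morphism $\xi:U\to\Y$. Two fibres of models are \emph{equivalent} if there is an isomorphism $\cZ_s\cong\cZ'_{s'}$ which identifies $\Delta_s$ with $\Delta'_{s'}$, and under which $\xi_s$ and $\xi'_{s'}$ are generically isomorphic.
\end{definition}

By Lemma \ref{lem:family}, a simultaneous canonical model of a family of volume $v$ over a smooth variety gives a model. Its fibres are equivalent exactly when the corresponding objects are isomorphic.

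\begin{proposition}[Separatedness]\label{prop:closed}
Given models over $S$ and $S'$, the set of $(s,s')\in S\times S'$ with equivalent fibres is closed.
\end{proposition}

\begin{proof}
Let $J$ be the reduced scheme of isomorphisms between the two stable families, which is finite over $S\times S'$. By Lemma \ref{lem:rigid}, the pullbacks of $\cZ$ and $\cZ'$ to $J$ are identified. Let $V$ be the intersection of the pullbacks of $U$ and $U'$. It is smooth over $J$ with non-empty irreducible fibres, and $\Isom_V(\xi,\xi')\to V$ is finite. We must show that the set of $j\in J$ for which this morphism has a rational section over $V_j$ is closed.

The set is constructible. Indeed, over a dense open subset of any irreducible subvariety of $J$, the irreducible components of the fibres of $\Isom_V(\xi,\xi')\to J$ correspond to those of the geometric generic fibre, with the same degrees over the fibres of $V$.

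Suppose that a smooth curve $C\to J$ meets the set densely. After a finite cover of $C$, there is then a rational section over $V_C$. As $V_C$ is normal and the morphism is finite, the section extends to all of $V_C$. So the whole curve lies in the set.
\end{proof}

\begin{proposition}[Limits]\label{prop:limits}
Consider a family of volume $v$ over an irreducible variety $S$. There are a smooth projective variety $T$, a dense open subset $T_0$ with a dominant morphism to $S$, and a stable family $(\cZ\times P,\Delta+\Theta)\to T$ such that:
\begin{enumerate}[(i)]
\item The sets $U(\cZ_t,\Delta_t)$ are the fibres of an open subset $U\subset\cZ$, and there is a morphism $\xi:U\to\Y$ lifting the map to $Y$ defined by $\Delta$.
\item Over $T_0$, these data are pulled back from a simultaneous canonical model over an open subset of $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
Shrink $S$ so that it has a simultaneous canonical model $\cZ_S$. By Lemma \ref{lem:family} this carries a quasimap $(\cZ_S,B_S,p)$, which is klt. Compactify $\cZ_S\to S$ and resolve $p$. Semistable reduction \cite{ALT} gives a smooth projective alteration $T$ of the base, and a projective modification $\cZ'$ of the main component of the pullback, such that $f:\cZ'\to T$ is semistable. We may assume that the toroidal boundary contains the exceptional divisors and the preimage of $B_S$. Here $\cZ'$ is smooth, and $p$ induces a morphism $p'$ on it.

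Let $B'$ be the horizontal part of the positive part of the crepant pullback of $B_S$. Its coefficients are less than one. By \cite{BCHM}, the klt pair $(\cZ',B'+\frac1mp'^*H)$ has a relative canonical model $\cZ$ over $T$. This carries a quasimap $(\cZ,B,p)$, and it agrees with the pullback of $\cZ_S$ over a dense open subset $T_0$.

Let $G$ be a simple normal crossing divisor on an open subset of $T$. By semistability, $(\cZ',B'+\frac1mp'^*H+f^*G)$ is lc for general $H$. Its relative canonical model is again $\cZ$, so the quasimap $(\cZ,B+f^*G,p)$ is lc. By Lemma \ref{lem:product} and the criterion recalled above, $(\cZ\times P,\Delta+\Theta)\to T$ is a stable family.

Let $U$ be the set of points of $\cZ\setminus\Supp B$ at which $\cZ\to T$ is smooth and $p$ is defined with value in $Y$. It is open, its fibres are the $U(\cZ_t,\Delta_t)$, and $\xi$ is defined on a dense open subset of it. For a horizontal prime divisor $E\subset U$, the index $e(E)$ can be computed on a general fibre, so it is $1$ by Lemma \ref{lem:regular}. After shrinking $T_0$, Lemma \ref{lem:purity} extends $\xi$ to $U|_{T_0}$.

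Finally, replace $T$ with a log resolution of $T\setminus T_0$, and then with a smooth Kawamata cover whose ramification indices along $T\setminus T_0$ are divisible by $e_0$. The stable family and $U$ pull back. By Lemma \ref{lem:purity}, $\xi$ now extends to all of $U$.
\end{proof}

\subsection{The moduli space}

\begin{proof}[Proof of Theorems \ref{thm:moduli} and \ref{thm:compact}]
Apply Proposition \ref{prop:limits} and Noetherian induction to the family of Proposition \ref{prop:bounded}. This gives a smooth projective variety $T$, possibly disconnected, with data as in Proposition \ref{prop:limits}, such that every object occurs over $T_0$. Let $\mu:T\to\SP$ be the induced morphism.

\smallskip\noindent\emph{Step 1: The quotient.}
Let $T^\circ\subset T$ be the open subset over which $\cZ_t$ is irreducible and $U_t$ is non-empty. Over $T^\circ$ we have a model. By Lemma \ref{lem:rigid}, $T^\circ$ is the preimage of a subset $\SP^\circ\subset\mu(T)$, which is open because $\mu$ is proper.

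By Proposition \ref{prop:closed}, equivalence of fibres is a closed equivalence relation on $T^\circ$. A point of $\SP^\circ$ determines $(Z,\Delta)$, and hence the morphism $U(Z,\Delta)\to Y$. This morphism has finitely many lifts by Lemma \ref{lem:lifts}. So each fibre of $T^\circ\to\SP^\circ$ is a finite disjoint union of closed equivalence classes, and each of its connected components lies in one class.

The relation therefore descends to a closed equivalence relation on the Stein factorisation of $T^\circ\to\SP^\circ$, which is normal and finite over $\SP^\circ$. A set-theoretic equivalence relation on a scheme finite over a base has a geometric quotient, finite over that base, and the quotient of a seminormal scheme is seminormal \cite[Lemmas 17 and 22]{Kol12}. We obtain a seminormal variety $Q$, finite over $\SP^\circ$, and a proper surjection $T^\circ\to Q$ whose fibres are the equivalence classes.

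\smallskip\noindent\emph{Step 2: Its points.}
By Theorem \ref{thm:variation} we have $\vol(\xi_t)\leq v$ on $T^\circ$, and the locus $T^v$ where equality holds is open. It is a union of equivalence classes, so it is the preimage of an open subset $M\subset Q$.

Let $t\in T^v$. We claim that $(\cZ_t,\Delta_t)$ is the pair attached to the object $\xi_t$, compatibly with the birational identification of both with $U_t$. Map a smooth curve to $T^v$ so that it passes through $t$ and meets $T_0$. By Proposition \ref{prop:special}, the pulled back family has a simultaneous canonical model near $t$. We thus have two stable families over the curve which agree generically. By finiteness of the scheme of isomorphisms they agree everywhere. The isomorphism is the identity on a common open subset of $U$ which meets every fibre, so the claim follows.

Hence two points of $T^v$ are equivalent exactly when their objects are isomorphic. Every object occurs, so the points of $M$ are the birational classes, which is (i). The family over $T^v$ gives (iii).

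\smallskip\noindent\emph{Step 3: The compactification.}
The morphism $M\to\mu(T)$ is quasi-finite. By Zariski's main theorem, $M$ is a dense open subset of a variety $\overline M$ which is finite over $\mu(T)$, and hence projective. The points of $\mu(T)$ are stable pairs $(\cZ_t\times P,\Delta_t+\Theta)$. The labelled divisors $\Theta_j$ record the projection to $P$, and $\Theta\sim_\Q\cO_P(N+2)$. So these points are stable maps of the stated form. This proves Theorem \ref{thm:compact}, and shows that $M$ is quasi-projective.

\smallskip\noindent\emph{Step 4: Families.}
Let $\phi:S\to M$ be the map of sets induced by a family of volume $v$. Suppose first that $S$ is smooth and that there is a simultaneous canonical model. The graph of $\phi$ is the image in $S\times Q$ of the closed subset of $S\times T^\circ$ given by Proposition \ref{prop:closed}, so it is closed. It lies in $S\times_{\SP^\circ}Q$, so it is finite and bijective over $S$. Thus $\phi$ is a morphism.

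Now let $S$ be seminormal. By Proposition \ref{prop:generic} and the case just treated, the graph of $\phi$ is constructible in $S\times\overline M$. By Proposition \ref{prop:special} and the same case, the composite of $\phi$ with any morphism from a smooth curve is a morphism. So the graph is closed. It is then proper and bijective over the seminormal variety $S$, and hence isomorphic to it. This proves (ii).

Finally, let $\psi$ be a map from the points of $M$ to a variety $M'$ which satisfies (ii). Its composite with $T^v\to M$ is a morphism. Its graph is the image of $T^v$ in $M\times M'$, so it is closed, and it is proper and bijective over $M$. Since $M$ is seminormal, $\psi$ is a morphism.
\end{proof}

\end{document}
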